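\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}

\title[Elastic media with planes of symmetry]{The inverse problem for the elastic Dirichlet-to-Neumann map in media with planes of symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Dirichlet-to-Neumann map $\Lambda$ of the anisotropic elastic wave equation in three dimensions. We show that $\Lambda$ determines a smooth density and stiffness tensor, with given Taylor series on the boundary, near a strictly convex boundary point and in regions foliated by strictly convex surfaces. The tensor has to satisfy explicit algebraic conditions, which hold for generic orthorhombic, monoclinic, tetragonal, trigonal and cubic materials. The planes of symmetry may vary from point to point, and need not be known unless they are tangent to the foliation. The proof uses the ray transforms contained in the lower order terms of the symbol of $\Lambda$.
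\end{abstract}

\maketitle

\section{Introduction and main results}
Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary. An elastic medium is a pair $(c,\rho)$ of a smooth positive definite stiffness tensor, $c_{ijkl}=c_{jikl}=c_{klij}$, and a smooth density $\rho>0$. Consider the problem
\[
\rho\,\partial_t^2u=\dv(c\nabla u)\ \text{ in }(0,T)\times\Omega,\qquad u|_{(0,T)\times\partial\Omega}=h,\qquad u=0\text{ near }t=0 .
\]
The Dirichlet-to-Neumann (DN) map sends $h$ to the traction $\Lambda h=(c\nabla u)\nu$.

Our goal is to recover $c$ and $\rho$ from $\Lambda$ when the material has planes of symmetry. Olivine and layered rocks with vertical fractures are orthorhombic, and many metals are cubic. Their orientation changes from point to point and is one of the unknowns. We prove local and global uniqueness for such media.

For isotropic media, the speeds and the density were recovered by Rachele \cite{R1,R2}, and under a foliation condition in \cite{SUV,Bh}. For transversely isotropic media, some parameters can be recovered from travel times when others are known \cite{dHUV,Zou}. Orthorhombic media were treated in \cite{dHNZ} when they are piecewise analytic, and general ones in \cite{CNO} when they are piecewise constant. The slowness surface of a generic tensor was studied by algebraic geometry in \cite{dHILV}. More recently, the linearized problem at a homogeneous isotropic medium was solved in \cite{LMOSZ}, rigidity of homogeneous Lam\'e systems was proved in \cite{ISY}, and the boundary values of generic media were determined in \cite{ISSW}, where the interior problem is recorded as open. We know of no interior uniqueness theorem for smooth orthorhombic, monoclinic or cubic media.

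Planes of symmetry are an obstacle in themselves. Travel times detect an oscillation of the medium with covector $\zeta$ through the rays orthogonal to $\zeta$. If $\zeta$ is normal to a plane of symmetry, those rays lie in the plane, and they see at most six of the $21$ moduli. The travel time problem is therefore not elliptic.

The results are as follows. We compare two smooth media on $\R^3$ which coincide outside $\Omega$; equivalently, two media in $\bar\Omega$ with the same Taylor series on $\partial\Omega$. We do not study the determination of those series. Set $a=c/\rho$. We assume that $a_1$ is \emph{regular}, an algebraic condition defined in section~\ref{s:reg}. Theorem~\ref{t:gen} says that it holds off a proper algebraic subset of each of the classes listed in the abstract. Isotropic and transversely isotropic tensors are not regular. The second medium is not assumed to be symmetric, regular or close to the first. In Theorem~\ref{t:loc} we show that if the DN maps agree for a short time near a strictly convex boundary point, then $(c_1,\rho_1)=(c_2,\rho_2)$ near that point. In Theorem~\ref{t:glob} we get the same in a region with a strictly convex foliation. In both theorems, a plane of symmetry of the first medium may be tangent to the convex surface only if the second medium shares it.

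Our starting point is the idea of Stefanov and Yang \cite{SY} for the scalar wave equation. Away from the diagonal, $\Lambda$ is a Fourier integral operator. Its canonical relation and the successive terms of its symbol give successive ray transforms of the coefficients, whether or not there are conjugate points. We carry this to all orders for the fastest (qP) wave in Theorem~\ref{t:ray}. The resulting transforms amount to the Taylor series of the qP scattering amplitude in the scattering angle. At the normal to a plane of symmetry, this series is elliptic on the even part of the unknown. On the odd part it gives a first order system with real characteristics, for which we prove an energy estimate.

The artificial boundary and the exponential weight come from Uhlmann and Vasy \cite{UV}; see \cite{PSUZ} for matrix weights. We invert the transforms by complex stationary phase, which was used in the analytic category in \cite{FSU}. The nonlinearity is removed by interpolation, as in \cite{SU}.

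\section{Preliminaries}
\subsection{Notation and terminology}
The dot product on $\C^3$ is bilinear, and $a(p\xi,q\eta)=a_{ijkl}p_i\xi_jq_k\eta_l$. The form $a(p\xi,p\xi)$ determines $a$ and is symmetric under the exchange $p\leftrightarrow\xi$. Define $\Gamma(\xi)$ by $q\cdot\Gamma(\xi)p=a(q\xi,p\xi)$, and set
\[
M=\Gamma(\xi)-\tau^2I,\qquad F=\det M,\qquad S=\{F=0\}\subset\PP^3 .
\]
A real positive definite $a$ is \emph{admissible} if the largest eigenvalue $G(\xi)$ of $\Gamma(\xi)$ is simple for all real $\xi\ne0$. Then $G$ is analytic. Being a maximum of positive quadratic forms, it has a positive definite Hessian. We always assume that $a_1(x)$ is admissible on $\bar\Omega$. \emph{Rays} are the projections of the bicharacteristics of $G_1/2$ on $G_1=1$. A level surface of $\varkappa$ is \emph{strictly convex}, as the boundary of $\{\varkappa<\text{const}\}$, if $(\varkappa\circ\gamma)''>0$ for the rays $\gamma$ tangent to it.

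A \emph{mirror} of $a$ is a plane whose reflection $R$ preserves $a$. A pair $f=(\dot c,\dot\rho)\in\C^{22}$ then splits into an even and an odd part, with $\dot\rho$ even. If the normal is $n=e_3$ and $\xi=(\xi',\xi_3)$, then
\begin{equation}\label{block}
\Gamma=\begin{pmatrix}\Gamma'(\xi')+\xi_3^2C&\xi_3W\xi'\\ \xi_3(W\xi')^T&\xi'\cdot C\xi'+a_{3333}\xi_3^2\end{pmatrix},
\end{equation}
where $C=(a_{\alpha3\beta3})$ and $W=C+(a_{\alpha\beta33})$. The polynomial $F$ is a cubic in $\xi_3^2$. We write $F_*$ for its derivative in that variable.

\subsection{Regular tensors}\label{s:reg}
For $\zeta\in\C^3\setminus0$, the chords of $S$ parallel to $\zeta$ form the surface
\[
X_\zeta=\big\{(\xi:\tau:\eps)\in\PP^4:\ F(\xi,\tau)=0,\ \ \eps^{-1}\big(F(\xi+\eps\zeta,\tau)-F(\xi,\tau)\big)=0\big\}.
\]
An admissible tensor is \emph{regular} if:
\begin{itemize}
\item[(R1)] $S$ has finitely many singular points, and none in the plane $\tau=0$.
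\item[(R2)] $X_\zeta$ is irreducible unless $\zeta$ is a multiple of the normal to a mirror.
\item[(R3)] For each mirror: (i) the discriminant of the cubic $F$ is irreducible in $\C[\xi',\tau^2]$; (ii) $\tr W\ne0$, and $\Gamma'(\xi')$ is not scalar for any $\xi'\in\C^2\setminus0$; (iii) if $(\Gamma'(\xi')-\xi'\cdot C\xi')\,b\equiv\ell(\xi')W\xi'$ with $b\in\C^2$ and $\ell$ linear, then $b=0$.
\end{itemize}
A \emph{class} is the space of tensors with one of the following sets of mirrors: none; $\xi_3=0$ (monoclinic); the coordinate planes (orthorhombic); those and $\xi_1=\pm\xi_2$ (tetragonal); the planes $\xi_i=\xi_j$ (trigonal); all nine planes $\xi_i=0$, $\xi_i=\pm\xi_j$ (cubic).

\begin{thm}\label{t:gen}
On each class there is a nonzero polynomial such that every admissible tensor at which it does not vanish is regular and has no mirrors other than those of the class.
\end{thm}

The proof is in the Appendix. Regularity is invariant under rotations.

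Let $\mathcal C=S\cap\{F_*=0\}$. By (R3)(i), the discriminant curve in the $(\xi',\tau)$ plane is reduced, with components of degree $6$ or $12$. On the other hand, $F|_{\xi_3=0}$ has factors of degree at most $4$. Hence, at a general point of each component of $\mathcal C$, we have $\xi_3\neq0$, the root is exactly double, and $F_*$ is a local coordinate on $S$. The direction of $F_{\xi'}$ is not constant on any component of $\mathcal C$. Otherwise all tangent lines to a component of the discriminant curve would meet at one point, and that component would be a line.

\subsection{The scattering form}
Let $\xi$ be real with $G(\xi)=1$, and let $\zeta\in\C^3\setminus0$ satisfy $\zeta\cdot G'(\xi)=0$. Consider the germ of $X_\zeta$ at $(\xi:1:0)$. It is smooth because $G''(\zeta,\bar\zeta)>0$. Its points are pairs $\xi_\pm$ on the complex qP sheet with $\xi_+-\xi_-=\eps\zeta$. With $p_\pm$ the eigenvectors at $\xi_\pm$, set
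\[
B\cdot f=\dot c(p_+\xi_+,p_-\xi_-)-\dot\rho\,p_+\cdot p_- .
\]
A \emph{row} at $(\xi,\zeta)$ is a linear combination of derivatives of the covector $B$ along the germ, taken at the base point. The space of rows does not depend on the normalization of $p_\pm$.

For a mirror with normal $e_3$, the field $\partial_3=\partial/\partial\xi_3$ is tangent to $S$ along $\mathcal C$. For odd $f$ and general $P\in\mathcal C$, set
\[
\Wr_P f=\dot c\big(\partial_3(p\xi),R(p\xi)\big)(P),
\]
where $p$ is a local nonvanishing section of $\ker M$ on $S$.

\begin{lemma}\label{l:alg}
Let $a$ be regular.
\begin{itemize}
\item[(a)] If $\zeta$ is not normal to a mirror and $B\cdot f\equiv0$, then $f=0$.
\item[(b)] If $\zeta$ is normal to a mirror, $f$ is even and $B\cdot f\equiv0$, then $f=0$.
\item[(c)] If $f$ is odd and $\Wr f\equiv0$ on $\mathcal C$, then $f=0$.
\end{itemize}
\end{lemma}

This is also proved in the Appendix. For $\zeta=n$, every row annihilates the odd part. The next lemma describes what happens for $\zeta$ near $n$.

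\begin{lemma}\label{l:rows}
Let $a(x)$ have a smooth field of mirrors with normals $n(x)$, and let $a(x_0)$ be regular. Let $\nu$ be real and not parallel to $n(x_0)$. Write $\zeta=n+\zeta'$ with $\zeta'\perp n$. For $(x,\xi,\zeta)$ near $(x_0,\xi_0,n(x_0))$, there are $44$ rows, depending smoothly on $(x,\xi,\zeta)$, of the form
\begin{equation}\label{rows}
\varrho_j=(v_j(x)\cdot\zeta')\,\ell_j(x)+\sum_{i,k}\zeta_i'\zeta_k'h_{jik},\qquad h_{jik}\text{ smooth}.
\end{equation}
The vectors $v_j\perp n$ are real, and $v_j\cdot\nu>0$. The covectors $\ell_1,\dots,\ell_{22}$ form a basis, and so do $\ell_{23},\dots,\ell_{44}$. No $v_j$ of the first group is parallel to one of the second.
\end{lemma}

\begin{proof}
Use a frame with $e_3=n(x)$, and set $\tau=1$. In this proof $\xi$ runs over $S$ near $\xi_0$. We look for chords $\xi_\pm=(\kappa\xi',m)\pm\xi_3\zeta$. At $\xi_0$ we have $\xi_3=0$, $\xi'\cdot F_{\xi'}\ne0$ and $F_*\ne0$. Apply the implicit function theorem to $F(\xi_+)+F(\xi_-)=0$ and $(F(\xi_+)-F(\xi_-))/\xi_3=0$. We get $\kappa$ and $m$ holomorphic in $(\xi,\zeta')$, and modulo $O(\zeta'^2)$,
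\[
\xi_+=\xi+Z,\qquad R\xi_-=\xi-Z,\qquad Z=\big(\xi_3\zeta',\,-\zeta'\cdot F_{\xi'}/2F_*\big).
\]
Take $p=\operatorname{adj}(M)e$ with a general constant vector $e$, and $p_+=p(\xi_+)$, $p_-=Rp(R\xi_-)$. The form $\dot c(\cdot,R\,\cdot)$ is symmetric for even $\dot c$ and skew for odd $\dot c$. Therefore
\[
B\cdot f=B|_{\zeta'=0}\cdot f_{\rm even}+2\dot c_{\rm odd}\big(\partial_Z(p\xi),R(p\xi)\big)+O(\zeta'^2).
\]
After multiplication by $F_*$, the two displayed terms are polynomials in $\xi$. By (R1), $F$ is irreducible. So a polynomial of bounded degree, taken modulo $F$, is a linear function of finitely many of its Taylor coefficients on $S$ at any point near $\xi_0$, with smooth dependence on that point and on $x$. Its value at any point $P(x)\in S$ is thus a row, up to $O(\zeta'^2)$.

By Lemma~\ref{l:alg}(b), suitable points give the rows $f_{\rm even}+O(\zeta')f$. Multiplying them by $v\cdot\zeta'$, with any real $v\perp n$, gives \eqref{rows} for the even covectors.

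A point $P\in\mathcal C$ gives $-(F_{\xi'}(P)\cdot\zeta')\Wr_Pf_{\rm odd}$. The direction of $F_{\xi'}$ is a nonconstant map to $\PP^1$ on each component of $\mathcal C$. Hence the general points where this direction is real and avoids a given finite set are Zariski dense in $\mathcal C$. By Lemma~\ref{l:alg}(c), the corresponding $\Wr_P$ span the odd covectors. Choose two bases among them, with disjoint sets of directions not orthogonal to $\nu$. We choose the points where the direction map is unramified. They then extend to smooth functions $P(x)$ with the same real directions.
\end{proof}

\section{Recovery of the ray transforms}\label{s:ray}
Set $f=(\dot c,\dot\rho)=(c_2-c_1,\rho_2-\rho_1)$. In this section and the next, we work in a small coordinate box $U$ about $x_0=0$, with coordinates $(y,r)\in\R^2\times\R$. We assume:
\begin{itemize}
\item[(A1)] $\supp f\cap U\subset\{r\ge|y|^2\}$, and $(r\circ\gamma)''<0$ at $0$ for the rays tangent to $r=0$ there.
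\item[(A2)] Each of those rays has a segment of length less than $T$, with $0$ in its interior and both ends outside $\bar\Omega$, which meets $\supp f$ at most at $0$.
\end{itemize}
Suppose $\supp f\subset\{\varkappa\le\varkappa(0)\}$ locally and the level surface is strictly convex. Then (A1) holds with $r=\varkappa(0)-\varkappa+\epsilon|y|^2$ for small $\epsilon>0$, after rescaling $y$.

\subsection{Geometric optics}
Let $\theta\in S^2$ be close to the circle of directions tangent to $r=0$. Let $\phi^\theta$ solve $G_1(x,d\phi)=1$ near $0$, smoothly in $\theta$, with $\phi^\theta(0)=0$ and with ray direction $\theta$ at $0$. Each of its rays near $0$ has a \emph{vertex} $z$, where $r$ is maximal. Let $\vartheta$ be the angle of the ray at $z$, and let $s$ be the time from the vertex. By (A1), $(z,\vartheta,s)$ are coordinates on the space of pairs $(x,\theta)$. A ray with $|z|<\delta$ can meet $\supp f$ only for $|s|\le C\sqrt\delta$.

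Fix a small $s_0>0$. The surfaces $\Sigma^\pm=\{\phi^\theta=\pm s_0\}$ meet these rays outside $\supp f$. Let $\omega$ denote coordinates on $\Sigma^-$. Since $G_1$ is a simple eigenvalue, the equation $\dv(c_1\nabla u)+k^2\rho_1u=0$ has formal solutions
\[
u=e^{ik\phi^\theta}A,\qquad A=\sum_{j\ge0}k^{-j}A^j .
\]
The term $A^0$ is parallel to $p$. The part of $A^j$ orthogonal to $p$ is found algebraically, and the parallel part solves a transport equation. The solution is determined by its \emph{datum} $\alpha(\omega)=p\cdot A|_{\Sigma^-}$, which may be any series in $1/k$. The $A^j$ are differential operators applied to $\alpha$.

Let $v$ be such a solution with phase $-\phi^\theta$ and a compactly supported datum $\alpha'$. After integration by parts in $\omega$, there is a unique expansion
\begin{equation}\label{I}
k^{-2}\!\int\big[\dot c(\nabla u,\nabla v)-k^2\dot\rho\,u\cdot v\big]dx=\sum_{l\ge0}k^{-l}\sum_\gamma\int\J^l_\gamma\,(\partial^\gamma_\omega\alpha)\,\alpha'\,d\omega ,
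\end{equation}
where the sums over $\gamma$ are finite. The functions $\J^l_\gamma(z,\vartheta)$ are weighted ray transforms of $f$ and its derivatives. The first one, $\J^0_0$, is a multiple of the linearized travel time.

\subsection{The transforms are controlled by the data}
\begin{thm}\label{t:ray}
Assume (A1), (A2) and $\Lambda_1=\Lambda_2$. Then for $z$ near $0$ and all $l,\gamma,\gamma'$,
\begin{equation}\label{J}
|\partial^{\gamma'}\J^l_\gamma(z,\vartheta)|\le C\|f\|_{L^2(U\cap\{r\le r(z)\})}.
\end{equation}
\end{thm}

The point is that the right-hand side contains no derivatives of $f$.

\begin{proof}
For $\kappa\in[0,1]$, consider the medium $(c_1,\rho_1)+\kappa f$ near $0$. Let $u_\kappa$ be its formal solution with the same phase and datum as $u$ on $\Sigma^-$. Near $\Sigma^+$, this solution is described by its phase, by the foot point $\omega_\kappa(x)$ of its rays, and by the coefficients of the operators which take $\alpha$ to the amplitudes. Denote this collection of functions by $\mathcal S_\kappa$.

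We show first that $\mathcal S_1=\mathcal S_0$. For a source supported outside $\bar\Omega$ at positive times, the retarded solutions for the two media agree outside $\bar\Omega$ up to time $T$. Indeed, take the first solution outside $\Omega$ and glue it to the solution for the second medium with the same Dirichlet data. The tractions match, so the result solves the second equation. This applies to smooth sources, and by continuity to all.

On the qP sheet the system is of real principal type. Hence wave front sets of solutions are invariant under the bicharacteristic flow, and microlocal solutions extend along it \cite{D}. Fix a segment as in (A2), and a datum $\alpha$ supported near it. The conormal wave $\int_1^\infty e^{ik(\phi^\theta-t)}A\,dk$ extends backward along the bicharacteristics. Cut it off in time while it is outside $\bar\Omega$; this produces an exterior source. In a conic neighborhood of the bicharacteristic, and near $0$, the two retarded solutions are microlocally the conormal waves of $u_0$ and $u_1$. Their difference vanishes outside $\bar\Omega$, and it solves the common equation outside $\supp f$. Propagating back from the far end of the segment, we see that the two waves differ by a smooth function near $\Sigma^+$. They therefore have the same singular support and the same full symbol for every $\alpha$. Thus $\mathcal S_1=\mathcal S_0$.

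Next, $\dot u=\partial_\kappa u_\kappa|_{\kappa=0}$ vanishes near $\Sigma^-$ and solves
\[
\dv(c_1\nabla\dot u)+k^2\rho_1\dot u=-\dv(\dot c\nabla u)-k^2\dot\rho\,u .
\]
By Green's formula, the integral on the left of \eqref{I} equals
\[
\int_{\Sigma^+}\big[(c_1\nabla\dot u)\nu\cdot v-\dot u\cdot(c_1\nabla v)\nu\big].
\]
So each $\J^l_\gamma$ is a finite combination, with smooth coefficients, of derivatives of $\partial_\kappa\mathcal S_\kappa|_{\kappa=0}$. Since $\mathcal S_1=\mathcal S_0$, the latter equals $-\int_0^1(1-\kappa)\partial_\kappa^2\mathcal S_\kappa\,d\kappa$.

Each derivative of each entry of $\mathcal S_\kappa$ is obtained by integrating finitely many ODEs along a ray of the medium $\kappa$. Those ODEs depend on $\kappa$ only through $\kappa\partial^jf$ with $|j|\le m$, for some $m$. Let $\epsilon$ be the $C^{m+2}$ norm of $f$ on $U\cap\{r\le r(z)\}$. By Gronwall's inequality, the perturbed ray stays within $C\epsilon$ of the ray $(z,\vartheta)$. So the derivatives of $f$ of order at most $m+2$ are $O(\epsilon)$ on it as well. Differentiating the ODEs once and twice in $\kappa$ gives the bounds $O(\epsilon)$ and $O(\epsilon^2)$. The left-hand side of \eqref{J} is therefore $O(\epsilon^2)$. Finally, $f$ is a fixed smooth function, so by Sobolev interpolation $\epsilon\le C\|f\|^{1/2}_{L^2(U\cap\{r\le r(z)\})}$.
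\end{proof}

\section{Interior uniqueness}
We say that condition (T) holds for a surface at a point $x_0$ if $a_1(x_0)$ is regular and each of its mirrors has the following two properties. It extends to a smooth field of mirrors of $a_1(x)$ near $x_0$. If it is tangent to the surface at $x_0$, then that field consists of mirrors of $a_2(x)$ as well.

\begin{thm}\label{t:loc}
Let two smooth media coincide outside $\Omega$. Assume that at $x_0\in\partial\Omega$ the boundary is strictly convex for the first medium and satisfies (T). Let $T>0$, let $V$ be a neighborhood of $x_0$ in $\partial\Omega$, and assume that $\Lambda_1h=\Lambda_2h$ on $(0,T)\times V$ for all $h\in C_0^\infty((0,T)\times V)$. Then $c_1=c_2$ and $\rho_1=\rho_2$ near $x_0$.
\end{thm}

We derive it from the following proposition.

\begin{prop}\label{p:main}
Assume (A1), \eqref{J}, and (T) for $\{r=0\}$ at $0$. Then $f=0$ near $0$.
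\end{prop}

\subsection{Test functions}
For $\lambda\ge1$ set $\E=\|e^{-\lambda r}f\|_{L^2(U)}$. Let $(\eta,\sigma)\in(\R^2\setminus0)\times\R$ and $\mu=|(\eta,\sigma,\lambda)|$, and let $y'$ be near $0$. Define
\[
\mu\psi(x)=(\sigma+i\lambda)r+|\eta|\,g(y),\qquad g(y)=\frac{\eta}{|\eta|}\cdot(y-y')\mp\frac K2|y-y'|^2 .
\]
Fix $K$ so large that $\pm g''\le2r''<0$ near $0$ along the rays tangent to the level sets of $r$. We allow the sign $\pm$ if $\lambda>0$ or $\pm\sigma>-|\eta|$. Each point of the half-sphere $\{\mu=1,\ \lambda\ge0\}$ has a compact neighborhood on which one sign is allowed. We keep $(\eta,\sigma,\lambda)/\mu$ in such a neighborhood. All estimates below are uniform in this point, in $\eta/|\eta|$ and in $y'$.

Let $\vartheta_0(z)$ be the angle of $\nabla g(z)$ plus $\pi/2$, and put $\beta=\vartheta-\vartheta_0(z)$. The ray with vertex $x$ and $\beta=0$ is annihilated by $\zeta(x)=d\psi(x)$. Let $\xi(x)$ be its covector at $x$. We write $\partial^\gamma B$ for the rows at $(\xi(x),\zeta(x))$, in smooth coordinates on the germ.

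\begin{lemma}\label{l:test}
Fix $J$ and $N$. For small $\delta$, there are differential operators $R_j$, depending smoothly on the parameters, such that for all $w=(w_\gamma)_{|\gamma|\le J}\in C_0^\infty(|x|<\delta)$,
\[
\bigg|\int e^{i\mu\psi}\Big(\sum_\gamma w_\gamma\,\partial^\gamma B+\sum_{j=1}^{N-1}\mu^{-j}R_jw\Big)\cdot f\,dx\bigg|\le C\mu^{-N}\|w\|_{C^m}\,\E ,
\]
where $m$ depends on $J$ and $N$.
\end{lemma}

\begin{proof}
\emph{The phase.} Fix an integer $L$, large in terms of $J$ and $N$. Let $\Phi(x,\theta,\eps)$ be the formal power series in $\eps$ solving
\begin{equation}\label{eik}
G_1(x,d\phi^\theta+\eps\,d_x\Phi)=1,\qquad \Phi|_{s=0}=h(z,\beta,\eps),
\end{equation}
where $h$ is a polynomial in $(\beta,\eps)$ with constant term $\psi(z)$. Set $\Psi=\Phi-\psi(x)$. At $\beta=\eps=0$,
\[
\Psi=\psi(z)-\psi(x)=\mu^{-1}s^2\big((\sigma+i\lambda)h_1\pm|\eta|h_2\big),\qquad h_2\ge h_1\ge1/C .
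\]
So there $\operatorname{Im}\Psi\ge0$, and $s=0$ is the only critical point. It is uniformly nondegenerate by our choice of sign.

As a Taylor series in $(s,\beta,\eps)$, $\Psi$ has a formal critical point $s=s_c(z,\beta,\eps)$. Adding to $h$ a term of degree $j$ in $(\beta,\eps)$ changes $\Psi$ by that term plus terms of higher degree. We can therefore choose $h$, degree by degree, so that the critical value vanishes to order $L$. After truncating the series,
\begin{equation}\label{Psi}
\Psi=E\,(s-s_c)^2+O(|(s,\beta,\eps)|^L),\qquad E\ne0 .
\end{equation}
From now on we use the coordinates $(x,\beta,s)$. On $s=s_c$ we have $d_x\Phi=\zeta(x)$ to order $L-1$. By \eqref{eik}, the map $(\beta,\eps)\mapsto(\xi_+,\xi_-)=(d\phi^\theta+\eps d_x\Phi,\,d\phi^\theta)|_{s=s_c}$ then parameterizes the germ of $X_{\zeta(x)}$ to that order.

\emph{The solutions.} Let $u$ be a formal solution with phase $\phi^\theta+\eps\Phi$, whose leading amplitude is a nonvanishing multiple of the eigenvector. Put $\eps=\mu/k$ and expand in $1/k$ for fixed $\mu$. Then $u$ becomes a formal solution with phase $\phi^\theta$. Each term of its datum is $e^{i\mu h(z,\beta,0)}$ times a polynomial in $\mu$ with smooth coefficients. Let $v$ have the datum $b(z)\delta^{(j)}(\beta)$ with $b\in C_0^\infty(|z|<\delta)$. Insert $u$ and $v$ in \eqref{I}, integrate in $\theta$, and take the coefficient of $\eps^l$. This is justified by mollifying $\delta^{(j)}$.

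On the right we get a finite sum of terms
\[
\mu^{m'}\int e^{i\mu\psi(z)}\,(\text{smooth})\,(\partial^{\gamma_1} b)\,(\partial^{\gamma_2}\J^{l'}_\gamma)(z,\vartheta_0(z))\,dz .
\]
Since $|d\psi|\ge1/C$, we may integrate by parts as often as we wish. We have $|e^{i\mu\psi(z)}|=e^{-\lambda r(z)}$, so \eqref{J} bounds these terms by $C\mu^{-N-1}\|b\|_{C^m}\E$.

On the left we get $\int e^{i\mu\psi}f\cdot\mathcal T\,dx$. Up to a constant,
\[
\mathcal T=\partial_\beta^j\partial_\eps^l\Big|_{\beta=\eps=0}\int e^{i\mu\Psi}\,e\,b(z)\,B(\xi_+,\xi_-)\,ds+\dots,
\]
where $e\neq0$ is smooth and $\xi_\pm$ are as above, without the restriction to $s=s_c$. The dots are finitely many terms of the same kind. They have other amplitudes, linear in the derivatives of $b$, and they carry factors $\mu^{-i}$ with $i\ge1$, since $1/k=\eps/\mu$. For $x\in\supp f$, the amplitudes are supported in $|s|\le C\sqrt\delta$.

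\emph{Stationary phase.} Let $\Psi_0=E(s-s_c)^2$, and let $\iota$ stand for $\beta$ or $\eps$. Both $\partial_\iota\Psi_0$ and $\partial_s\Psi_0$ are divisible by $s-s_c$, the second one with a nonvanishing quotient. So $V_\iota=\partial_\iota+d_\iota\partial_s$, with $d_\iota=-\partial_\iota\Psi_0/\partial_s\Psi_0$, is a smooth vector field. It annihilates $\Psi_0$ and is tangent to $s=s_c$. Integrating by parts in $s$, we get
\[
\partial_\iota\int e^{i\mu\Psi}q\,ds=\int e^{i\mu\Psi}\big(V_\iota q+(\partial_sd_\iota)q+i\mu(V_\iota\Psi)q\big)ds .
\]
Iterate this and set $\beta=\eps=0$. By \eqref{Psi}, a term containing $\mu^i$, $i\ge1$, has an amplitude vanishing to order $i(L-1)-C_J$ at $s=0$.

We now use the stationary phase expansion for phases with $\operatorname{Im}\Psi\ge0$ and one nondegenerate critical point \cite[Theorem~7.7.5]{H}. Its term of order $\mu^{-1/2-i}$ involves at most $2i$ derivatives of the amplitude at that point. Hence the terms containing positive powers of $\mu$ are $O(\mu^{-N-1})$ when $L$ is large. The other terms expand as $\mu^{-1/2}$ times a series in $1/\mu$, whose coefficients are differential operators applied to $b$ at $z=x$.

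Sum over $\gamma=(j,l)$ with $|\gamma|\le J$, using functions $b=b_\gamma$. By the Leibniz rule, the leading coefficient is $\sum_\gamma(Qb)_\gamma V^\gamma B$. Here $Q$ is a triangular matrix of differential operators with nonvanishing functions on the diagonal, so it has a differential inverse. The $V^\gamma B$ at $s=\beta=\eps=0$ are the derivatives of $B$ on the germ in the coordinates $(\beta,\eps)$. Take $b=Q^{-1}w$. The remainder of the expansion contributes $O(\mu^{-N})\int_U e^{-\lambda r}|f|\,dx=O(\mu^{-N}\E)$.
\end{proof}

\subsection{The weighted estimate}
\begin{proof}[Proof of Proposition~\ref{p:main}]
Let $\chi\in C_0^\infty(|x|<\delta)$ equal $1$ on $\supp f\cap U\cap\{r\le r_0\}$, with $r_0>0$ small. Set $f_\lambda=\chi e^{-\lambda r}f$. We quantize symbols by
\[
\Op(q)h(x')=(2\pi)^{-3}\iint e^{i(y-y')\cdot\eta+i(r-r')\sigma}q\,h(x)\,dx\,d\eta\,d\sigma ,
\]
in the calculus with parameter $\lambda$ and weight $\mu$. For small $\delta$, the substitution $\eta\mapsto\eta\mp\frac K2|\eta|(y-y')$ is a diffeomorphism of $\R^2\setminus0$. It turns the exponential times $e^{-\lambda r}$ into $e^{i\mu\psi}e^{-ir'\sigma}$. We can thus apply Lemma~\ref{l:test} to the inner integral.

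Cover the half-sphere by finitely many small patches, and then take $\delta$ small. Let $q(\eta,\sigma,\lambda)$ be an element of a subordinate partition of unity. Set $w=\chi_1\Op(q)f_\lambda$, where $\chi_1\in C_0^\infty(|x|<2\delta)$ equals $1$ on $\supp\chi$. We claim that
\begin{equation}\label{claim}
\|w\|\le C\lambda^{-1/2}\E
\end{equation}
in $L^2$. Let $\zeta_0=(\sigma+i\lambda)dr+\eta\cdot dy$ at the center of the patch and at $x=0$.

Assume first that $\zeta_0$ is not normal to a mirror. By Lemma~\ref{l:alg}(a), the rows of some order $J$ span all covectors. By compactness, this holds for all parameters in the patch, all $\eta/|\eta|$ and all small $x,y'$. So the leading term in Lemma~\ref{l:test} has a smooth right inverse, and successive approximations remove the terms $\mu^{-j}R_jw$. We obtain
\[
\int e^{i\mu\psi}A\cdot f\,dx=O(\mu^{-4}\E)
\]
for every amplitude $A$ supported in $|x|<\delta$ with bounded $x$-derivatives. Integration in $(\eta,\sigma)$ gives $|w|\le C\lambda^{-1}\E$.

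If $\zeta_0$ is normal to a mirror tangent to $r=0$, then $f(x)$ is even for that field of mirrors, by (T). The same argument applies on the bundle of even pairs, by Lemma~\ref{l:alg}(b).

It remains to treat $\zeta_0$ normal to a mirror which is not tangent to $r=0$. Then $\lambda=0$ and $\eta\ne0$ at the center of the patch. All amplitudes are therefore classical symbols in $(\eta,\sigma,\lambda)$. Let $\zeta'$ now denote the projection of $(\sigma+i\lambda)dr+\eta\cdot dy$ to $n(x)^\perp$. Take the rows \eqref{rows} with $\nu=dr$, extended homogeneously of order one, and apply Lemma~\ref{l:test} with $N=5$. The terms $R_j$ give operators of order zero applied to $e^{-\lambda r}f$. So do the commutators with the cutoffs and the reduction of the amplitudes to $x=x'$. Hence
\begin{equation}\label{sys}
\|\Op(\varrho_j)w\|\le C\E,\qquad \varrho_j=(v_j\cdot\zeta')\ell_j+\sum\zeta_i'\zeta_k'h_{jik},
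\end{equation}
with $h_{jik}$ of order $-1$.

For $\zeta'\ne0$, the numbers $v_j\cdot\zeta'$ are all nonzero in at least one of the two groups. Also $|\operatorname{Im}\zeta'|\ge\lambda/C$. On a small patch we thus have
\[
\sum_j\varrho_j^*\varrho_j\ge C^{-1}\big(|\operatorname{Re}\zeta'|^2+\lambda^2\big)I .
\]
Let $H$ denote any of the operators $\lambda$ and $\Op(\operatorname{Re}\zeta_i')$. The sharp G\aa rding inequality for systems states that a nonnegative matrix symbol of order two gives an operator bounded below by $-C\Op(\mu)$; see \cite[\S18.6]{H}. Apply it, with a microlocal cutoff, to $\Op(\mu^{-1/2})w$. By \eqref{sys} and $\|w\|\le C\E$,
\begin{equation}\label{half}
\|\Op(\mu^{-1/2})Hw\|\le C\E .
\end{equation}

Now pair $\Op(\varrho_j)w$ with $\ell_j\cdot w$ and take imaginary parts. Modulo order zero, the quadratic part of $\varrho_j$ is a sum of operators $H\Op(h)H'$ with $h$ of order $-1$. By \eqref{half}, it contributes $O(\E^2)$. Since $v_j$ is real, $\Op(v_j\cdot\operatorname{Re}\zeta')$ is symmetric modulo order zero. What is left is
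\[
\lambda\int(v_j\cdot dr)\,|\ell_j\cdot w|^2\,dx\le C\E^2 .
\]
We have $v_j\cdot dr>0$, and the $\ell_j$ span. This proves \eqref{claim}.

Summing over the patches, we get
\[
\|f_\lambda\|\le C\lambda^{-1/2}\E\le C\lambda^{-1/2}\big(\|f_\lambda\|+e^{-\lambda r_0}\big).
\]
Hence $\|f_\lambda\|\le Ce^{-\lambda r_0}$ for large $\lambda$, and $f=0$ in $U\cap\{r<r_0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:loc}]
Strict convexity gives (A1), and it gives (A2) with arbitrarily short segments. In the proof of Theorem~\ref{t:ray}, we then need only sources close to $x_0$ and short times. By finite speed of propagation, their Cauchy data are supported in $V$. So the local equality of the DN maps suffices for \eqref{J}, and Proposition~\ref{p:main} applies.
\end{proof}

\section{Applications and Examples}
\begin{thm}\label{t:glob}
Let two smooth media coincide outside $\Omega$. Let $\varkappa$ be smooth near $\bar\Omega$, and set $\Omega_0=\bar\Omega\cap\{\varkappa>\varkappa_0\}$. Assume that at each point of $\Omega_0$ we have $d\varkappa\ne0$, and that the level surface there is strictly convex for the first medium and satisfies (T). Assume that all segments of rays in $\Omega_0$ have length less than $T$. If $\Lambda_1=\Lambda_2$ on $(0,T)\times\partial\Omega$, then $c_1=c_2$ and $\rho_1=\rho_2$ in $\Omega_0$.
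\end{thm}

Conjugate points are allowed. A finite $T$ exists if the conditions on $\varkappa$ hold on the closure of $\Omega_0$, since $e^{C\varkappa}$ is then uniformly convex along the rays for large $C$.

\begin{proof}
If the conclusion fails, the maximum of $\varkappa$ on $\supp f$ is attained at some $x_0\in\Omega_0$. Then (A1) holds at $x_0$. Along a ray tangent to the level surface at $x_0$, the function $\varkappa$ has no local maximum while the ray stays in $\bar\Omega$. So $\varkappa$ increases in both directions, and the ray does not meet $\supp f$ again before it leaves $\bar\Omega$. This gives (A2). By Theorem~\ref{t:ray} and Proposition~\ref{p:main}, $f=0$ near $x_0$, which is a contradiction.
\end{proof}

\begin{example}
Let $a_1(x)$ be obtained by a smooth field of rotations from a field with values in one class, off the exceptional set of Theorem~\ref{t:gen}. Then its mirrors form smooth fields. Suppose that $a_1$ is $C^1$ close to a constant tensor of this kind. Take $\varkappa=|x-x_*|^2$, with $x_*$ far away in a direction not normal to a mirror. Then Theorem~\ref{t:glob} applies in all of $\Omega$. In particular, a generic cubic crystal with slowly varying orientation and arbitrary density is distinguished by $\Lambda$ from every other smooth medium with the same exterior.
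\end{example}

\begin{example}
Let $x_3$ be the depth. Let $a_1$ be orthorhombic, off the exceptional set, with one mirror horizontal. Assume that $\partial_{x_3}G_1>0$ for horizontal covectors. Then the level surfaces of $\varkappa=-x_3$ are strictly convex, and the other two mirrors are transversal to them. Thus $\Lambda$ determines the nine moduli, the azimuth of the vertical mirrors and the density, among all media with a horizontal mirror. No smallness is needed.
\end{example}

\appendix
\section{Two algebraic results}
\subsection{Proof of Lemma~\ref{l:alg}}
By (R1), $F$ is irreducible, the cone over $S$ is normal, and the curve $\det\Gamma=0$ is smooth. Points where $M$ has corank two or more are singular on $S$. So $\Gamma(\xi)$ is a cyclic matrix outside a finite subset of $\PP^2$. This has two consequences.

($\alpha$) \emph{A matrix of forms of degree at most one which commutes with $\Gamma$ is scalar.} Indeed, it equals $\alpha_0+\alpha_1\Gamma+\alpha_2\Gamma^2$ with coefficients regular off a finite set. They are therefore polynomials, and $\alpha_1,\alpha_2$ have negative degree.

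($\beta$) \emph{Let $E$ be a symmetric matrix of quadratic forms with $p\cdot Ep=0$ for all eigenvectors $p$ of $\Gamma(\xi)$. Then $E=[\Gamma,O]$ with $O$ constant and skew.} Indeed, $\tr E\Gamma^j=0$ for all $j$. Where $\Gamma$ is cyclic, this is the condition for solving $E=[\Gamma,O]$. The skew solution is unique, because the commutant consists of symmetric matrices. So it is regular off a finite set and homogeneous of degree zero, hence constant.

(a) Let $M_\pm=M(\xi_\pm,\tau)$, with $\xi_-=\xi$ and $\xi_+=\xi+\eps\zeta$. Define $\mathcal B$ by
\[
q\cdot\mathcal Bp=\dot c(q\xi_-,p\xi_+)-\dot\rho\,\tau^2q\cdot p .
\]
By (R2), $p_-\cdot\mathcal Bp_+=0$ on all of $X_\zeta$. Let $\mathcal M$ be the module of matrices over $\C[\xi,\tau,\eps]$ modulo those of the form $M_-N+N'M_+$. The determinants $F_\pm$ are coprime, so every relation $M_-N+N'M_+=0$ has the form $N=N_0M_+$, $N'=-M_-N_0$. Thus $\mathcal M$ has a free resolution of length two. Its associated primes are therefore among the components of $\{F_+=F_-=0\}$, namely $X_\zeta$ and $\{\eps=F=0\}$. At their generic points $M_\pm$ have corank one and $\partial_\eps F_+\ne0$. There $\mathcal M$ is the function field, and the class of $N$ is $p_-\cdot Np_+$. It follows that
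\[
\eps\mathcal B=M_-N+N'M_+
\]
with $N,N'$ linear. By parity, we may take them independent of $\tau$.

The $\tau^2$ terms give $N+N'=\eps\dot\rho I$. At $\eps=0$ we get $[\Gamma,N]=0$, so $N=(w\cdot\xi)I+\eps N_0$ by ($\alpha$), with $w$ and $N_0$ constant. Hence
\[
\mathcal B=-(w\cdot\xi)\big(\partial_\zeta\Gamma+\eps\Gamma(\zeta)\big)+M_-N_0+(\dot\rho-N_0)M_+ .
\]
At $\eps=0$ the left side is symmetric, so $N_0$ is a scalar plus a skew matrix, by ($\alpha$). The $\eps^2$ terms give $(\dot\rho-N_0)\Gamma(\zeta)=0$, and $\Gamma(\zeta)$ has rank at least two by (R1). A scalar plus a skew $3\times3$ matrix of rank at most one is zero. So $N_0=\dot\rho I$, and
\[
\dot c(p\xi,p\xi)=\dot\rho\,a(p\xi,p\xi)-2(w\cdot\xi)\,a(p\xi,p\zeta).
\]
Exchanging $p$ and $\xi$ gives $(w\cdot\xi)a(p\xi,p\zeta)=(w\cdot p)\,p\cdot\Gamma(\xi)\zeta$. If $w\neq0$, then $\det\Gamma$ vanishes on the line $w\cdot\xi=0$, which is impossible. So $\dot c=\dot\rho a$ and $\mathcal B=\dot\rho M_-$. The $\eps$ term of $\mathcal B$ at $\xi=\zeta$ is then $\dot\rho\,\Gamma(\zeta)=0$. Hence $f=0$.

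(b) The chords are $(\xi,R\xi)$, so $\dot c(p\xi,R(p\xi))-\dot\rho\,p\cdot R\Gamma p$ vanishes on $S$. By ($\beta$) and parity,
\[
\dot c(p\xi,R(p\xi))=\dot\rho\,p\cdot R\Gamma p+\kappa\,(Jp')\cdot(\Gamma p)',
\]
where $J$ is the rotation by $\pi/2$ and $\kappa$ is a constant. The left side is symmetric under $p\leftrightarrow\xi$. Compare the terms $\xi_3^2p'p'$ and $p_3^2\xi'\xi'$ on the right, using \eqref{block}. We get $4\dot\rho\,C+\kappa(CJ+J^TC)=0$. Multiplying by $C^{-1}$ and taking the trace gives $\dot\rho=0$. The terms with $\xi_3p_3$ show that $\kappa J^TW$ is symmetric, that is, $\kappa\tr W=0$. So $\kappa=0$ and $\dot c=0$.

(c) An odd tensor has the form
\[
\dot c(q\eta,p\xi)=\varphi(o;p',\xi')+(h\cdot o)\,p_3\xi_3+(q\eta\leftrightarrow p\xi),\qquad o=\eta_3q'+q_3\eta' ,
\]
with $h\in\C^2$ and with $\varphi$ trilinear and symmetric in its last two arguments. Define a skew matrix $A$ by $q\cdot Ap=\dot c(q\xi,R(p\xi))$, and set $N(p)=\dot c(pe_3,R(p\xi))$. Then
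\[
A_{\alpha3}=\xi_3^2h_\alpha-\varphi(\xi';e_\alpha,\xi'),\qquad N(p)=\varphi(p';p',\xi')-p_3^2\,h\cdot\xi' .
\]

Let $M_3=\partial_3M$. On the smooth part of $S$ we can solve $My_0=Ap$ locally, because $p\cdot Ap=0$. Set
\[
y=y_0+\frac{N(p)-p\cdot M_3y_0}{p\cdot M_3p}\,p .
\]
This is independent of $y_0$ and linear in $p$. The denominator is a unit times $\xi_3F_*$. On $\mathcal C$ we have $M\partial_3p=-M_3p$, so the numerator there is $N(p)+\partial_3p\cdot Ap=\Wr f=0$. Hence $\xi_3y$ is regular on the smooth part of $S$.

The dual of $\ker M$ is the cokernel of $M$. It is a Cohen--Macaulay module on the cone over $S$, so its sections extend across the singular points. Therefore $\xi_3y=Kp$ for a matrix $K$ of linear forms. By parity, we may take $K$ independent of $\tau$ and with $K(R\xi)=RK(\xi)R$. The definition of $y$ and ($\beta$) give
\begin{equation}\label{K}
[\Gamma,K]=\xi_3A,\qquad \xi_3N(p)-p\cdot M_3Kp=p_3\,b\cdot(\Gamma p)'-(b\cdot p')(\Gamma p)_3 ,
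\end{equation}
with $b\in\C^2$. By the first identity and ($\alpha$), $K$ is symmetric. At $\xi_3=0$ its upper block commutes with $\Gamma'$, so that block is scalar by (R3)(ii). Thus
\[
K=\begin{pmatrix}k_1(\xi')I&\xi_3z\\ \xi_3z^T&k_3(\xi')\end{pmatrix},\qquad z\in\C^2 .
\]
The terms $p_3p'$ in the second identity of \eqref{K} read
\[
-(k_1+k_3)W\xi'-2\xi_3^2(C+a_{3333})z=(\Gamma'-\xi'\cdot C\xi')b+\xi_3^2(C-a_{3333})b .
\]
By (R3), $b=0$ and $k_1+k_3=0$. By positivity, $z=0$. The first identity now gives $A_{\alpha3}=(k_3-k_1)(W\xi')_\alpha$, so $h=0$. The terms $p_3^2$ in the second identity give $a_{3333}k_3=0$. Hence $K=0$ and $A=0$. So $\varphi$ is skew in its first and last arguments and symmetric in the last two, and therefore $\varphi=0$. \qed

\subsection{Proof of Theorem~\ref{t:gen}}
We work in the complexified class. All conditions below define constructible sets. It is enough to show that each is Zariski dense, and for an open condition one example suffices. Every class contains the cubic tensors
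\begin{equation}\label{cub}
\Gamma=A\,\xi\xi^T+B\diag(\xi_i^2)+s\,\sigma_1I ,
\end{equation}
where $\sigma_1,\sigma_2,\sigma_3$ are the elementary symmetric functions of $\xi_1^2,\xi_2^2,\xi_3^2$. We mostly use $(A,B)=(1,-1)$. Then $F=-F_0(\tau^2-s\sigma_1,\xi)$, where
\[
F_0(\lambda,\xi)=\lambda^3-\sigma_2\lambda-2\sigma_3 .
\]
The discriminant of $F_0$ is a multiple of $\Delta=\sigma_2^3-27\sigma_3^2$. The curve $\Delta=0$ is the image of the conic $\sum m_i^2=0$ under $\xi_i=m_i^{-3}$, so it is irreducible. Moreover, $\Delta$ is not a proper power. Indeed, on $\xi_3=1$ its lowest term is $(\xi_1^2+\xi_2^2)^3$, and the next one is not divisible by $\xi_1^2+\xi_2^2$. So $\Delta$ is an irreducible polynomial.

\emph{Condition (R1).} Singular points with $\tau\ne0$ lie over singular points of $\Delta=0$, so there are finitely many. The curve $\tau=0$ is the pullback, under $x_i=\xi_i^2$, of the cubic $s\sigma_1\sigma_2-s^3\sigma_1^3-2\sigma_3=0$. For small $s\ne0$, this cubic misses the vertices of the coordinate triangle and meets each side in three distinct points. It can be singular only near a vertex. There, in the chart $x_3=1$, its only critical value is $s^2/2+O(s^3)\neq0$. So the pullback is smooth.

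\emph{Condition (R3).} Fix one of the nine planes, and take coordinates adapted to it. Replace $\tau^2$ by $s\tau^2$, and use $\lambda$ as the variable of the cubic, so that $\xi_3^2=\tau^2-\xi'\cdot\xi'-\lambda/s$. As $s\to\infty$, the discriminant tends to a multiple of $\Delta$ with $\xi_3^2$ replaced by $\tau^2-\xi'\cdot\xi'$. This is irreducible in $\C[\xi',\tau^2]$, which proves (i).

For (ii) and (iii), take general $A$ and $B$ in \eqref{cub}. For a coordinate plane,
\[
\Gamma'-\xi'\cdot C\xi'=A\xi'\xi'^T+B\diag(\xi_1^2,\xi_2^2),\qquad W=AI .
\]
For a diagonal plane,
\[
\Gamma'-\xi'\cdot C\xi'=A\xi'\xi'^T+B\diag(0,\xi_2^2-\xi_1^2/2),\qquad W=\diag(A+B,A).
\]
In both cases (ii) is clear. In (iii), the first component determines $\ell$, and the second then gives $b=0$.

\emph{Condition (R2).} All components of $X_\zeta$ are surfaces. A component either lies over a line in $S$ through $(\zeta:0)$, or dominates $S$. The dominant ones correspond to the orbits of the Galois group of $t\mapsto F(\eta+t\zeta,\tau)$ on pairs of distinct roots. So we must exclude lines and show that this transitive group is $2$-transitive. We do this in four steps.

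1. \emph{$S$ contains no line.} This is an open condition. A line in $S$ lies over a line $L\subset\PP^2$ on which $F_0$ has a quadratic root $\lambda=q(\xi)$, with $q+s\sigma_1$ a square.

There are only finitely many such pairs $(L,q)$. Suppose that $L$ misses the vertices. Then the products $\xi_j\xi_k$ form a basis of the quadratic forms on $L$. At $\xi_i=0$ the roots of $F_0$ are $0$ and $\pm\xi_j\xi_k$. So $q$ has coefficients $0,\pm1$ in this basis, and $L$ is a component of one of finitely many curves $F_0(q(\xi),\xi)=0$. Suppose next that $\xi=(x,\kappa x,z)$ on $L$, with $\kappa\ne0$. Then
\[
F_0=\lambda^3-\kappa^2x^4\lambda-x^2z^2\big((1+\kappa^2)\lambda+2\kappa^2x^2\big).
\]
Comparing coefficients gives $q=q_0x^2$ with $q_0\in\{0,\pm\kappa\}$ and $(1+\kappa^2)q_0+2\kappa^2=0$. This leaves finitely many $\kappa$.

If $q+s\sigma_1$ is a square on $L$ for infinitely many $s$, then $q$ and $\sigma_1$ are multiples of the same square. So $L$ is tangent to $\sigma_1=0$ at a zero of $q$, where $\sigma_3=0$ as well. This is the case $\kappa=\pm i$ above, which has no root. Thus $S$ contains no line for general $s$.

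2. \emph{The case $\det\Gamma(\zeta)=0$.} The degree is five. A transitive subgroup of $S_5$ not contained in $A_5$ is $2$-transitive. So we need the discriminant of the binary quintic not to be a square, for all such $\zeta$. This is an open condition.

Take $A=0$, $s=1$ and a general $B$. Then $F=\prod(q_i-\tau^2)$ with $q_i=\sigma_1+B\xi_i^2$, and one or two of the $q_i(\zeta)$ vanish. The discriminant is a nonzero square times the product of the discriminants of the remaining quadratic factors. Those are irreducible. Suppose that $q_1(\zeta)=0$ and the other two discriminants are proportional. Then the dual forms of $q_2$ and $q_3$ agree on $\zeta^\perp$. This forces $\zeta\parallel(0,1,\pm1)$, where $q_1\ne0$. So the discriminant is not a square.

3. \emph{The case $\det\Gamma(\zeta)\ne0$.} The degree is six, and primitive groups of degree six are $2$-transitive. Suppose that there are blocks of size $m=2$ or $3$. The symmetric functions of the block of a root $t$ are integral elements of the function field of the cone over $S$. By normality, they are forms in $(\eta,\tau,t)$ of degrees $1,\dots,m$. They are constant on the block, so those of degree less than $m$ do not depend on $t$. It follows that $F$ is a polynomial, over $\C[\eta,\tau]$, in a form $Q=t^m+\dots$ with $Q|_{t=0}=0$. The top coefficients of $F$ determine $Q$, so $Q$ is even in $\tau$.

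If $m=2$, then $F$ is invariant under a linear reflection of $\C^3$ which reverses $\zeta$. This case is treated in step 4.

If $m=3$, then $\partial_\zeta F$ is divisible by the quadric $\partial_\zeta Q$. The $\tau^4$ coefficient of $\partial_\zeta F$ is $\partial_\zeta\tr\Gamma$, a nonzero linear form when $\tr\Gamma$ is nondegenerate. So $\partial_\zeta Q$ contains $\tau^2$, and $\partial_\zeta F$ has a root $\tau^2$ which is a quadratic form in $\xi$. The existence of $\zeta$ with such a root is a closed condition where $\tr\Gamma$ is nondegenerate. For $(A,B)=(1,-1)$ it reads
\[
2s(\zeta\cdot\xi)(3q^2-\sigma_2)+q\,\partial_\zeta\sigma_2+2\partial_\zeta\sigma_3=0 ,
\]
with $q$ a quadratic form. Suppose this held along a sequence $s\to\infty$, with $\zeta$ of unit length. Then $q$ would be bounded, and in the limit $\sigma_2=3q^2$. This is false.

4. \emph{Every linear reflection preserving $F$ is a mirror of the class.} Let $e_1,e_2$ be the first two symmetric functions of the eigenvalues of $\Gamma$. The quartic $I_2=e_1^2-3e_2$ does not change when $s\sigma_1I$ is added to $\Gamma$. For \eqref{cub},
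\[
I_2=(A+B)^2\sigma_1^2-3B(2A+B)\sigma_2 .
\]
Choose a cubic tensor $a_0$ with $I_2=\sum\xi_i^4$. For $a$ near $a_0$, the quartic $I_2$ is smooth and has finitely many linear symmetries. So for all but finitely many $s$, a reflection preserving the polynomial $F$ of $\Gamma+s\sigma_1I$ preserves $I_2$, $e_1$ and $\sigma_1$.

The orthogonal reflections preserving $\sum\xi_i^4$ are the nine mirrors. The linear group acts properly on smooth quartics, with finite stabilizers. Hence, for $a$ near $a_0$, each orthogonal reflection preserving $I_2$ is close to one of the nine, and at most one is close to each. A general quadratic form invariant under the mirrors of the class is preserved by none of the other mirrors among the nine. Perturb $a_0$ within the class so that $e_1$ changes by a small multiple of such a form. For all $a$ in a neighborhood of the perturbed tensor, only the mirrors of the class remain, for all but finitely many $s$. So the condition holds on a dense set.

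A mirror of $a$ preserves $F$, so step 4 also proves the last claim of the theorem. \qed

\end{document}
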